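# Breaking the $n^{3/2}$ barrier for monotone bipartite graph properties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial monotone property of bipartite graphs with $n$ vertices on each side has bounded-error randomized query complexity $\Omega(n^{3/2+c})$, for an absolute constant $c>0$. The best previous bound was $\Omega(n^{3/2})$, due to Sun and Wang, and this is where graph packing runs out.

Our proof applies the OSSS inequality after fixing all but a polynomially small fraction of the input. The main work is to show that this conditioning does not help an algorithm locate any particular edge. For this we refine the revealment argument of Schramm and Steif: they stop following a Fourier monomial at the first query that hits it, while we follow it until the hits contain a matching of a prescribed size.

## 1 Introduction

A *bipartite graph property* is a function $f:\{0,1\}^{n\times n}\to\{0,1\}$ that is invariant under permuting rows and under permuting columns. It is *nontrivial* if it is not constant, and *monotone* if adding edges cannot destroy it. A deterministic algorithm for such a property must read all $n^2$ entries in the worst case [Yao88].

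Let $R(f)$ be the number of queries needed by a randomized algorithm with error at most $1/3$. The Yao–Karp conjecture, or randomized Aanderaa–Karp–Rosenberg conjecture, says that $R(f)=\Omega(n^2)$ for nontrivial monotone properties of graphs and of bipartite graphs. Our main result is a new lower bound in the bipartite case:

**Theorem 1.** There is an absolute constant $c>0$ such that every nontrivial monotone bipartite graph property satisfies $R(f)=\Omega(n^{3/2+c})$.

The same bound follows for the expected cost of zero-error algorithms.

For a property $f$ of general graphs, let $f^*(G)=1-f(\overline G)$ be its dual. Let $w(f)$ be the least number of non-isolated vertices in a graph accepted by $f$ or $f^*$.

**Corollary 2.** Every nontrivial monotone property of $n$-vertex graphs satisfies $R(f)=\Omega(\min\{n^{3/2+c},\,w(f)^2\})$.

These results do not settle the conjecture. The constant $c$ is small, and for general graphs we pass $n^{3/2}$ only when $w(f)\ge n^{3/4+\Omega(1)}$.

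### 1.1 Background and context

| Reference | Lower bound | Applies to |
|---|---|---|
| [Yao91] | $n\log^{1/12}n$ | graphs |
| [Kin91] | $n^{5/4}$ | graphs |
| [Haj91] | $n^{4/3}$ | graphs and bipartite graphs |
| [CK01] | $n^{4/3}\log^{1/3}n$ (zero error) | graphs and bipartite graphs |
| [SW26] | $n^{3/2}$ | graphs and bipartite graphs |
| **This work** | $n^{3/2+c}$ | bipartite graphs |

**Packing.** The earlier bounds in the table use the fact that a 1-certificate and a 0-certificate cannot be placed edge-disjointly. Two random graphs of degree $\sqrt n\log n$ already cannot be so placed. This makes $n^{3/2}$ the natural limit of the method, and Sun and Wang [SW26] reach it.

**Influences.** O'Donnell, Saks, Schramm and Servedio [OSSS05] proved the bound $\Omega(n^{4/3}/p^{1/3})$, where $p\le1/2$ is the critical probability. Their argument uses only transitivity, and for transitive functions it is essentially tight at $p=1/2$ [BSW05]. We build on this argument and use the full symmetry of a bipartite property.

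## 2 Overview of our approach

Suppose an algorithm makes about $n^{3/2}$ queries, so that it reads each entry with probability about $\delta=n^{-1/2}$. The OSSS inequality says that the total influence $I$ is at least about $1/\delta$. Monotonicity gives $I\le\sqrt p\,n^{3/4}$.

Now fix all but a $\theta$ fraction of the input. The remaining influence is $\theta I$. If the algorithm still reads each entry with probability about $\delta$, we get $I\ge1/(\theta\delta)$. This is a contradiction once $1/\theta$ exceeds $(p/\delta)^{1/2}$ by a power of $n$.

The difficulty is that the fixed part might lead the algorithm to a particular entry. We reduce this possibility to a question about input densities $h^2$, where $h$ has degree about $\ell\approx1/\theta$.

### 2.1 Our key new tool: a multi-hit expansion

We follow each monomial of $h$ until the queries that hit it contain $r+1$ disjoint entries. The monomials that get this far contribute about $\ell^{r+2}\pi$. Here $\pi$ is the probability of finding $r+1$ disjoint entries in a much simpler experiment, in which only a few rows and columns have been tampered with.

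For $p$ near $1/2$ we take $r=3$, and a crude bound on $\pi$ suffices. For smaller $p$, an algorithm can recognize a row of unusual degree and concentrate on its neighbors. We prevent this by adding *decoy* rows and columns of every unusual degree. Then $r=1$ suffices for sparse thresholds.

In the intermediate range we take $r=2$. An algorithm can still concentrate on the common neighbors of two lines. It can afford this for only a few pairs, and we treat those pairs separately.

## 3 Preliminaries

A *line* is a row or a column. Entries are *disjoint* if they share no line. For a set $T$ of entries, $\nu(T)$ is the largest number of pairwise disjoint entries in $T$. By König's theorem it is also the least number of lines covering $T$. We write $T-e$ for $T$ with both lines through $e$ deleted. The *block* of a set of disjoint entries is the submatrix spanned by their lines.

Fix a small constant $\varepsilon>0$ and a much smaller $c>0$. Let $n$ be large and $\delta=n^{-1/2}$. We write $a\lesssim b$ for $a\le n^{O(c)}b$. A quantity is *negligible* if it is $\exp(-\Omega(\log^3n))$, and we omit negligible additive terms.

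Suppose for contradiction that an algorithm $A$ computes $f$ with $q=n^{3/2+c}$ queries and error $n^{-10}$. By majority voting, refuting this proves Theorem 1 with constant $c/2$. We may assume that $A$ first permutes rows and columns uniformly at random.

**Product measures.** Let $\mu$ be a product measure with $\Pr[x_e=1]=p_e$. Let $\chi_e$ be $x_e$ normalized to mean 0 and variance 1, and let $\chi_H=\prod_{e\in H}\chi_e$. Write $g=\Pi_eg+\chi_eD_eg$, where $\Pi_e$ averages over $x_e$ and $D_eg$ does not depend on $x_e$. For a set $S$, the operators $\Pi_S$ and $D_S$ are the corresponding products. The operator $N_t$ resamples each entry with probability $1-e^{-t}$. Norms are in $L^2(\mu)$ unless indicated.

Let $\mathrm{Inf}_e(f)=2p_e(1-p_e)\Pr[e\text{ is pivotal}]$.

**Fact 3** ([OSSS05, Theorem 3.2]). For independent $x,x'$ drawn from a product measure,
$$\Pr[f(x)\ne f(x')]\le2\Pr[A(x)\ne f(x)]+\sum_e\Pr[A\text{ queries }e]\,\mathrm{Inf}_e(f).$$

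**Fact 4** ([OS07]). For every set $S$ of entries,
$$\tfrac12\sum_{e\in S}\mathrm{Inf}_e(f)\le\Big(\sum_{e\in S}p_e\Pr[A\text{ queries }e]\Big)^{1/2}+n^{-8}.$$

Indeed, by monotonicity the left side is $\mathbb E[f\sum_{e\in S}(x_e-p_e)]$. Replace $f$ by $A$, drop the unqueried entries, and apply Cauchy–Schwarz.

**The three regimes.** Let $p_0=n^{-\alpha}$ be the edge probability at which $\mathbb Ef=1/2$. By passing to the dual, assume $p_0\le1/2$. If $\alpha>1/2+7c$, Facts 3 and 4 already give the contradiction $1\le O(qn^{-2}\sqrt{p_0q})+o(1)=o(1)$. Otherwise we use the following parameters, and put $\ell=\theta^{-1}\log^6n$.

| Regime | Range | $1/\theta$ | $r$ | $\eta$ |
|---|---|---|---|---|
| dense | $\alpha\le\varepsilon$ | $n^{0.26}$ | 3 | $n^{O(\varepsilon)}\delta$ |
| intermediate | $\varepsilon<\alpha\le1/5$ | $n^{4c}(p_0/\delta)^{1/2}$ | 2 | $n^{2c}\delta$ |
| sparse | $1/5<\alpha\le1/2+7c$ | $n^{4c}(p_0/\delta)^{1/2}$ | 1 | $n^{2c}\delta$ |

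**The hard distribution.** In the dense regime, every entry has probability $p=p_0$ and every line is *ordinary*.

In the other two regimes, let $\kappa=\sqrt{np_0}$ and $M=\lceil\theta^2n\rceil$. For each integer $|i|\le\log^3n$, designate $M$ rows and $M$ columns as *decoys of type $i$*. The remaining lines are ordinary and have type 0. Set
$$p_{uv}=p\big(1+(i_u+i_v)/\kappa\big),$$
where $i_u,i_v$ are the types. By monotonicity and continuity, some $p\in[0.9p_0,1.1p_0]$ gives $\mathbb Ef=1/2$; we fix it. In these two regimes,
$$\ell^2\lesssim p/\delta,\qquad \delta\lesssim p,\qquad 1/M\lesssim p\delta.\tag{1}$$

An entry is ordinary if both its lines are, and is a *decoy entry* otherwise. Sections 5–8 apply equally after the status of $O(1)$ lines is changed.

Let $L=\log^4n$. By a Chernoff and union bound, except with negligible probability,
$$\text{every }a\times b\text{ submatrix has at most }4pab+L(a+b)\text{ ones.}\tag{2}$$

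**The reader.** Let $B=\log^{12}n$, multiplied by $p^{-4}$ in the dense regime. The *reader* simulates $A$. When $A$ has made $n/B$ queries in a line, the reader declares that line *heavy*. It then *completes* the line, reading the unread entries in a fresh uniformly random order. Let $Q$ be the set of entries read. In the intermediate regime, Section 8 adds further declarations and a rule for aborting. The following properties always hold.

- **(R1)** $|Q|=O(Bq)$. A line not yet declared heavy has at most $2n/B$ read entries. A line declared heavy is completed at once.
- **(R2)** The reader is symmetric under row and column permutations. The completion orders affect none of its decisions.
- **(R3)** It aborts only if (2) fails.

**Lemma 5 (Light reading).** Consider $m\ge n^{0.1}/p$ positions of one line. Suppose their values are independent with the probabilities of some type. Alternatively, suppose the positions are ordinary and hold a uniformly random arrangement of $mp\pm O(\sqrt{mp}\log^2n)$ ones. Compare this law with independent values of any type. Except with negligible probability, the likelihood ratio of the answers is at most 2 as long as $O(m\log^{-12}n)$ positions have been read.

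*Proof.* Except with negligible probability, each answer is 1 with conditional probability $p(1+O(\log^3n/\sqrt{mp}))$. For arrangements this is hypergeometric concentration. So each step has $\chi^2$-divergence $O(\log^6n/m)$. The log-likelihood ratio therefore has drift and variance $O(\log^{-6}n)$, and its increments are at most $n^{-0.04}$. Apply Freedman's inequality [Fre75]. ∎

## 4 The lower bound from a revealment estimate

Call $h$ *tame* if it does not depend on decoy entries, $|h|\le\exp(O(\log^2n))$, and its Fourier weight above degree $\ell$ is negligible. Sections 5–8 prove the following.

**Proposition 6.** Every tame $h$ satisfies:

1. $\mathbb E[h^2\,\mathbf 1_{e_0\in Q}]\le\eta\|h\|^2$ for every ordinary entry $e_0$;
2. $\mathbb E(h-\Pi_Qh)^2\le o(1)\|h\|^2$.

Draw $z\sim\mu$. Let $J$ contain all decoy entries, and each ordinary entry independently with probability $1-e^{-\theta}$. Obtain $x$ from $z$ by resampling $J$. Put $\Phi_e(z)=\Pr[A\text{ queries }e\text{ on }x\mid z]$.

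**Lemma 7.** For every entry $e$, we have $\Phi_e(z)=O(\eta)$ except with probability $n^{-10}$.

*Proof.* First let $e$ be ordinary. Let $F$ be the probability, given the ordinary entries, that the reader reads $e$ or aborts. Put $F_t=N_tF$, so that $\Phi_e\le F_\theta$. Let $K=\lceil10\log n\rceil$ and $m(t)=\mathbb EF_t^K$. By Markov's inequality it suffices to show that $\|F_\theta\|_K=O(\eta)$. We may assume $\|F_\theta\|_K\ge\delta$.

Since $m(0)\le1$, some $t\le\theta$ has $-m'(t)/m(t)\le K\log n/\theta$. Let $g=F_t^{K/2}/\sqrt{m(t)}$. The Stroock–Varopoulos inequality
$$(a^{K/2}-b^{K/2})^2\le\tfrac K2(a-b)(a^{K-1}-b^{K-1})$$
gives $\sum_H|H|\hat g(H)^2\le K\log n/\theta$.

Put $h=N_sg$ with $s=\theta/(100K\log n)$. Then $h$ is tame and $\|h-g\|\le0.1$. The set where $F_t<\|F_t\|_K/2$ has $g^2$-mass at most $2^{-K}$. Hence
$$\|F_\theta\|_K/8\le\|F_t\|_K/8\le\mathbb E[h^2F_t]=\mathbb E[N_t(h^2)F].$$
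Now $N_t(h^2)$ is an average of squares of random restrictions of $h$. All but a negligible fraction of these restrictions are tame. By Proposition 6(1) and (R3), the right side is $O(\eta)$.

If $e$ is a decoy entry, make its lines ordinary. Until $e$ is read or one of these lines is declared heavy, Lemma 5 shows that this changes probabilities by a factor of at most 4. This holds for each fixed $z$. Now apply the same argument in the new measure, with $F$ averaged over all the original decoy entries. ∎

*Proof of Theorem 1.* The function $h(z)=\mathbb E[f(x)\mid z]-\frac12$ is tame and has mean zero. Conditionally on the reader's run, $\Pi_Qh$ also has mean zero. So Proposition 6(2) gives
$$\mathrm{Cov}(f(x),f(z))=\mathbb E[fh]=\mathbb E[A\cdot(h-\Pi_Qh)]+o(1)=o(1).$$
Thus $\Pr[f(x)\ne f(z)]=\frac12-o(1)$.

Apply Fact 3 conditionally on $J$ and on the entries outside $J$, and then average. The event that $e$ is queried and the event that $e$ is pivotal do not depend on the value of $e$. With Lemma 7 we get
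$$\tfrac12-o(1)\le O(\eta)\Big(\theta\sum_e\mathrm{Inf}_e(f)+\sum_{e\text{ decoy}}\mathrm{Inf}_e(f)\Big).$$

By Fact 4, the first sum is $O(\sqrt{pq})$. In the dense regime the right side is therefore $n^{O(\varepsilon)-0.01}=o(1)$.

In the other regimes there are $O(\theta^2n^2\log^3n)$ decoy entries, each queried with probability $O(\eta)$. By Fact 4, the second sum is $O(\theta\sqrt p\,n^{3/4+c}\log^2n)$. The right side is then $O(n^{-c}\log^2n)=o(1)$. Both cases are contradictions. ∎

## 5 The multi-hit expansion

Let $e_1,e_2,\dots$ be the entries read, and let $Q_t=\{e_1,\dots,e_t\}$. Let $\mathcal F_t$ record the reader's coins and the first $t$ answers, so that it determines $e_{t+1}$. The *hits* of $H$ are the entries of $H\cap Q_t$, listed in reading order. For a weight $\omega$ on such lists, define
$$g[\omega]_t=\sum_H\hat g(H)\,\chi_H\,\omega(H\cap Q_t).$$
We may fix a set $U_0$ of lines and ignore all hits in them. Unless stated otherwise, $U_0$ is empty.

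Let $\omega_e(T)=\mathbf 1[\nu(T)=\nu(T-e)=r]$. A new hit $e$ raises $\nu$ from $r$ to $r+1$ exactly when $\omega_e(T)=1$. Hence
$$h=\sum_{j=0}^rh[\nu=j]_t+\sum_{s\le t}\chi_{e_s}\,(D_{e_s}h)[\omega_{e_s}]_{s-1}.\tag{3}$$
We call the last sum the *remainder*. It is controlled by the following variant of the orthogonality argument in [SS10].

**Lemma 8.** Let $g_t$ be a polynomial of degree at most $\ell$ in the entries outside $Q_t$, with $\mathcal F_{t-1}$-measurable coefficients. Then
$$\mathbb E\Big(\sum_t\chi_{e_t}g_t\Big)^2\le(\ell+1)\sum_t\mathbb Eg_t^2.$$

*Proof.* Suppose first that every $g_t$ is homogeneous of degree $j$, and let $s<t$. Given $\mathcal F_{t-1}$, the function $\chi_{e_s}g_s$ has degree at most $j$ in the unread entries. The function $\chi_{e_t}g_t$ is homogeneous of degree $j+1$ in them. So the terms are orthogonal. In general, apply Cauchy–Schwarz over $j$. ∎

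### 5.1 Markings

A *marking* is a list $C=(c_1,\dots,c_s)$ of distinct entries, called marks. Each $c_i$ may *open* one line through it, provided that this line contains no earlier mark.

A list $T$ *fits* $C$ if it contains the marks in this order, and each of its other entries lies in an opened line and precedes the mark that opens it. A *combination* of markings is a weight $\sum_Ca_C\mathbf 1[T\text{ fits }C]$ with bounded coefficients and bounded lengths.

Let $Y$ be a set of at most three lines, and let $e$ be an entry outside them. We allow $e$ to be absent, in which case $T-e=T$. The *crossing entry* of $y\in Y$ is the entry where $y$ meets a line of $e$. A marking is *based on $Y$* if:

- it contains pairwise disjoint marks $f_y\in y$, for $y\in Y$, all disjoint from $e$;
- only these marks open lines, and $f_y$ can open only $y$;
- every other mark lies in the block of the $f_y$ or is a crossing entry.

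The marking is *lean* if some $y\in Y$ is not opened and its crossing entry is not marked.

Let $\mathcal A_Y(T)$ indicate that $Y$ covers $T$ and $\nu(T-e)=|Y|$. Let $\mathcal U_Y(T)$ indicate that, in addition, $Y$ is the only minimum cover.

**Lemma 9.** $\mathcal A_Y$ is a combination of markings based on $Y$, and $\mathcal U_Y-\mathcal A_Y$ is a combination of lean ones. For each $j\le3$, the weight
$$\mathbf 1[\nu(T)=\nu(T-e)=j]-\sum_{|Y|=j}\mathcal A_Y(T)$$
is a combination of lean markings based on $j$ lines.

*Proof.* Suppose $\mathcal A_Y(T)=1$. We treat the rows of $Y$; the columns are treated separately in the same way. Initially, *forbid* the columns of $Y$ and the column of $e$. The rows can be matched into unforbidden columns. Repeat the following step until no row remains.

Let $(y,v)$ be the latest entry of $T$ in a remaining row and an unforbidden column.

- If the other remaining rows can be matched avoiding $v$, put $f_y=(y,v)$ and let it open $y$. Remove $y$ and forbid $v$.
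- Otherwise, by Hall's theorem, some set $Y_0$ of the other rows has exactly $|Y_0|$ unforbidden neighbors, including $v$. Such sets are closed under intersection, so take the smallest. Leave its rows unopened, and take as their $f$'s the lexicographically first perfect matching to these neighbors. Remove these rows and forbid these neighbors.

Finally, mark every entry of $T$ except those that lie in an opened line before its opening mark. The resulting marking is based on $Y$, and $T$ fits it.

Any $T'$ that fits this marking produces the same marking. Indeed, each chosen $(y,v)$ is marked, and each competing unmarked entry precedes an opening mark that is no later than $(y,v)$. The first alternative is certified by the $f$'s. The second is certified by the rows $Y_0$, whose unforbidden entries are all marked. So these markings partition the support of $\mathcal A_Y$.

For the remaining claims we use the structure of minimum covers [DM58]. Call a nonempty set of rows of $Y$ *tight* if it has equally many neighbors in $T$ outside $Y$. Define tight sets of columns likewise. Minimal tight sets are disjoint and have disjoint neighborhoods.

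If $Y'$ is another minimum cover, then the rows of $Y\setminus Y'$ are tight or empty, and so are its columns. Conversely, swapping a tight set for its neighbors gives another minimum cover. So $Y$ is the unique minimum cover exactly when it has no tight set. Also, exactly one minimum cover has no tight set of columns.

Expand each of these two conditions by inclusion–exclusion over families of minimal tight sets. The empty family gives $\mathcal A_Y$. For a nonempty family, specify and mark its finitely many entries outside the other lines of $Y$. Leave its lines unopened, forbid its neighbors, and run the procedure on the remaining lines. A tight line has no crossing entry in $T$, because $\nu(T-e)=|Y|$. So the resulting markings are lean. ∎

### 5.2 From markings to planted runs

For a function $g$ and a marking $C$, let $\Pr_C$ be the law of the following run. Draw a *teacher* with density proportional to $(D_Cg)^2$.

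- Marks are answered with density $(1+\chi^2)/2$ relative to $\mu$.
- Entries of $U_0$ are answered by the teacher. So are entries of an opened line that are read before its opening mark.
- All other answers are fresh samples from $\mu$.

**Lemma 10.** Let $\omega$ be a combination of markings avoiding $U_0$, and let $|g|\le\exp(O(\log^2n))$. For a stopping time $\sigma$ and an event $E\in\mathcal F_\sigma$,
$$\mathbb E\big[\mathbf 1_E\,g[\omega]_\sigma^2\big]\lesssim\sum_{C:\,a_C\ne0}\|D_Cg\|^2\,\Pr_C[E,\text{ the marks are read in order by time }\sigma]+e^{-n^c/2}.$$
For the empty marking alone, the inequality holds with constant 1.

*Proof.* Let $\lambda=n^c$. Consider a Hilbert-space process $G_t=P_tG_{t-1}+\xi_td_t$ with $G_0=0$. Here the contraction $P_t$ and the vector $d_t$ are predictable, and $\xi_t$ has conditional mean 0 and variance 1. Put $V_t=\sum_{s\le t}(1+\xi_s^2)\|d_s\|^2$, and assume $V_t\le2^{\lambda-2}$. We claim that, except with probability $O(\lambda e^{-\lambda})$,
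$$\|G_t\|^2\le O(\lambda)(V_t+2^{-\lambda})\quad\text{for all }t.\tag{4}$$

Let $b_s=\langle P_sG_{s-1},d_s\rangle$ and $S=\max_{s\le t}\|G_s\|^2$. Then
$$S\le V_t+2\max_{t'\le t}\sum_{s\le t'}\xi_sb_s,\qquad\sum_{s\le t}(1+\xi_s^2)b_s^2\le SV_t.$$
Since $e^{u-u^2/2}\le1+u+u^2/2$, the process $\exp\big(a\sum\xi_sb_s-\frac{a^2}2\sum(1+\xi_s^2)b_s^2\big)$ is a supermartingale, as in [BT08]. So, with the stated probability, $S\le V_t+2\lambda/a+aSV_t$ for all $a=2^j$ with $|j|\le\lambda$. Take $a$ within a factor 2 below $1/(2V_t+2^{1-\lambda})$. This proves (4).

Now split $\omega$ into $O(1)$ parts. In each part, the markings have the same length and the same pattern of opened rows and columns. Fix a suffix $C'$, and let $U$ consist of $U_0$ and the lines opened by $C'$. Define
$$G^{C'}_t=(D_{C'}g)[\omega_{C'}]_t,\qquad\omega_{C'}(T)=\sum_{C''}a_{(C'',C')}\mathbf 1[T\text{ without the lines }U\text{ fits }C''].$$

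Suppose the prefixes $C''$ are nonempty. Reading an entry of $U$ does not change $G^{C'}$. Reading any other entry gives
$$G^{C'}_t=\Pi_{e_t}G^{C'}_{t-1}+\chi_{e_t}G^{(e_t,C')}_{t-1}.$$
Condition in advance on the values $x_U$ of the lines $U$. Then (4) applies in $L^2$ of the unread entries outside $U$, and yields
$$\mathbb E\big[(G^{C'}_t)^2\mid\mathcal F_t,x_U\big]\lesssim\sum_{s\le t}(1+\chi_{e_s}^2)\,\mathbb E\big[(G_{s-1}^{(e_s,C')})^2\mid\mathcal F_{s-1},x_U\big]+2^{-\lambda}.$$
When $C'$ is a whole marking $C$, the function $G^C_t$ is $a_C$ times an average of $D_Cg$ over entries outside $U$. Its conditional second moment is then at most $a_C^2\,\mathbb E[(D_Cg)^2\mid x_U]$.

Iterate, starting from the empty suffix. The step at $c_i$ integrates out the entries of its opened line that were still unread at that time. A marking read in order therefore contributes
$$a_C^2\prod_i(1+\chi_{c_i}^2)\cdot\mathbb E[(D_Cg)^2\mid x_S],$$
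where $S$ consists of $U_0$ and the entries of opened lines read before their opening marks. After the unread part of $U_0$ is integrated out, this is $2^{|C|}a_C^2\|D_Cg\|^2$ times the likelihood ratio of $\Pr_C$.

There are $n^{O(1)}$ suffixes, and all the functions involved are bounded by $\exp(O(\log^2n))$. So the failures of (4) contribute at most the stated error. ∎

**Experiments.** An *experiment* consists of:

- pairwise disjoint ordinary entries $f_1,\dots,f_s$, with fixed answers on their block;
- some *open* lines through these entries;
- a teacher on the positions where an open line meets an ordinary line outside the block.

The open line through $f_i$ is answered by the teacher until $f_i$ is read. Lines of $U_0$ are answered by the teacher throughout. All other answers are fresh.

We require the teacher to be *typical*. This means that, on the open lines of each direction, every pattern of values whose expected count is $m$ occurs $m\pm O(\sqrt m\log^2n)$ times. By (R2), we may randomly permute the teacher's positions.

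Let $g$ be $h$ or $D_eh$, with $h$ tame. Then only ordinary marks matter in Lemma 10, and atypical teachers contribute negligibly. Suppose all marks lie in the block. Conditioning on the teacher and summing over the $O(1)$ possible block answers bounds $\Pr_C$ by probabilities in experiments.

A marking based on $j$ lines is determined by $e$ and its $j$ entries $f_y$, up to $O(1)$ choices. Summing over such markings therefore gives
$$\sum_C\|D_Ch\|^2\lesssim\ell^j\|h\|^2,\qquad\sum_e\sum_C\|D_CD_eh\|^2\lesssim\ell^{j+1}\|h\|^2.\tag{5}$$

Lemma 8 still applies, with negligible error, when $g_t$ is a predictable combination of markings applied to $D_{e_t}h$. To see this, note that a single marking multiplies by $\chi_C$ and averages over predictably chosen read entries. It thus increases $L^2$ norms by at most $n^{O(1)}$, so the part of $h$ above degree $\ell$ contributes negligibly.

Apply Lemma 10 to $D_eh$ just before $e$ is read, and sum over $e$. With Lemma 8 and (5), we obtain
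$$\mathbb E(\text{remainder})^2\lesssim\ell^{r+2}\,\pi\,\|h\|^2.\tag{6}$$
Here $\pi$ bounds the probability, in any experiment on $e$ and the $r$ entries $f_y$ (and on $e_0$, if its lines form $U_0$), that $e$ and all the $f_y$ are read.

From now on we omit the factor $\|h\|^2$ from our bounds.

## 6 Dense thresholds

Call an entry $f_i$ of an experiment *settled* once it is read or an open line through it is declared heavy.

**Lemma 11.** In the dense regime, consider an experiment with at most five entries and five open lines, at most four of them parallel. The probability that at least $j$ entries are settled is $\lesssim p^{-O(1)}\delta^j$.

*Proof.* We use induction on $j$. By a union bound, assume that $f_1,\dots,f_j$ are settled first, in this order. Until $f_j$ is settled, no open line through $f_j,\dots,f_s$ is heavy.

Replace the teachers of these lines by $\mu$, one at a time. Given the remaining parallel teachers, a line splits into cells according to their pattern. Each cell has $\Omega(np^3)$ positions, and Lemma 5 applies to it. So these replacements cost a constant factor.

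Next, treat the block entries on the lines of $f_j,\dots,f_s$ as non-block entries. Those on a remaining open line join the teacher with their fixed values. All fresh answers at these entries agree with the fixed values with probability $p^{O(1)}$, so this costs a factor $p^{-O(1)}$.

We now have an experiment on $f_1,\dots,f_{j-1}$, and we need these entries to be settled and $f_j\in Q$. Permutations of non-block lines that preserve the teacher also preserve the experiment. They move $f_j$ to at least $p^{O(1)}n^2$ places. By (R1), the requirement $f_j\in Q$ therefore contributes a factor $\lesssim p^{-O(1)}\delta$. ∎

*Proof of Proposition 6 in the dense regime.* For part 1, let $U_0$ be the two lines of $e_0$, and use (3) at the end of the run. By Lemmas 9–11 and (5), for $j\le3$,
$$\mathbb E\big[\mathbf 1_{e_0\in Q}\,h[\nu=j]^2\big]\lesssim p^{-O(1)}\ell^j\delta^{j+1}\le p^{-O(1)}\delta.$$
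By (6), the remainder contributes $\lesssim p^{-O(1)}\ell^5\delta^4\lesssim p^{-O(1)}n^{-0.2}\delta$.

For part 2, take $U_0=\varnothing$, so that $h[\nu=0]=\Pi_Qh$. The other terms of (3) contribute $\lesssim p^{-O(1)}\ell\delta=o(1)$. ∎

## 7 Sparse thresholds

The estimates in this section also hold in the intermediate regime.

Consider an experiment with one entry $f_1$ and at most one open line. Run it until $f_1$ is read or one of its lines is declared heavy. Lemma 5, symmetry and (R1) give
$$\Pr[f_1\in Q]=O(Bq/n^2).\tag{7}$$
The same argument proves (7) under $\mu$ for decoy entries.

**Lemma 12.** Let $y$ be any row, $u\ne y$ an ordinary row, and $v\ne v'$ ordinary columns. Condition $\mu$ on the values of at most three entries of $y$ in ordinary columns. Then $\Pr[(y,v),(u,v')\in Q]\lesssim\delta^2$.

*Proof.* Conditioning on an entry $(y,w)$ multiplies the density by at most $O(1+x_{yw}/p)$. Let $\mathcal K$ be the class of $y$: either the ordinary rows or the decoys of its type. Thus $1/|\mathcal K|\lesssim p\delta$. Under $\mu$, define
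$$a_y=\frac1n\sum_{w\text{ ordinary}:\,(y,w)\in Q}(1+x_{yw}/p),\qquad b_w=\frac{|Q\cap\text{column }w|}n.$$
Except with negligible probability, (2) holds and every row has $O(np)$ ones, so $a_y=O(1)$. Also $\mathbb Ea_y\lesssim\delta$ by (7), and $\|b\|_1\lesssim\sqrt n$ by (R1).

Average over $y\in\mathcal K$, over $u$, and over the columns involved. The probability is then
$$\lesssim\frac1{n|\mathcal K|}\,\mathbb E\sum_{y\in\mathcal K}\sum_wa_y(1+x_{yw}/p)\,b_w.$$
Write $a$ and $b$ as mixtures of indicator vectors. Then (2) gives
$$\sum_{y,w}x_{yw}a_yb_w\lesssim p\|a\|_1\|b\|_1+\|a\|_1+\|b\|_1.$$
So the probability is
$$\lesssim\frac1n\Big(\delta\sqrt n+\frac\delta p+\frac{\sqrt n}{p|\mathcal K|}\Big)\lesssim\delta^2.\qquad∎$$

**Lemma 13.** Consider an experiment on $f_1,f_2$ with at most one open line through each, and with at most one open line in total in the sparse regime. Then $\Pr[f_1,f_2\in Q]\lesssim\delta^2$.

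*Proof.* A *contact* is one of the following events.

- A block entry is read. This is a contact at both its lines.
- A block line is declared heavy. This is a contact at that line.
- There are two parallel open lines, and one of them has been read at $10np/B$ positions where the other's teacher is 1. This *exposure* is a contact at the former line.

Except with negligible probability, no exposure occurs while neither open line is heavy. To see this, reveal both teacher values at a position as soon as either line is read there. At most $4n/B$ positions are revealed, and each teacher value is 1 with conditional probability at most $2p$.

Suppose $f_1,f_2\in Q$. Consider the first contact that shares no line with some earlier contact. The earlier contacts pairwise share a line, so they are all at a single line $y$. By a union bound, fix $y$, and say it is a row. Let $u$ be the other block row, and let $v_1,v_2$ be the block columns.

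*Stop* at the first contact not at $y$. The block entries of $u$ have not been answered before the stop, so we may make them fresh. Suppose neither of the two disjoint contacts is an exposure. Since heavy lines are completed, continuing the run gives
$$(y,v_j),(u,v_{3-j})\in Q\quad\text{for some }j.\tag{8}$$

*Case 1: no open line is declared heavy before the stop.* Then there are no exposures. Lemma 5 replaces the teachers by $\mu$, first one given the other and then the remaining one. Lemma 12 now bounds the probability of (8).

*Case 2: an open line is declared heavy before the stop.* This line must be $y$. Condition on its teacher. If there is another open line, replace its teacher by $\mu$ using Lemma 5. This is valid up to the stop, because that line has been neither exposed nor declared heavy.

Consider the joint law of the answers and of all coins other than the completion orders. We claim that, on the event that $y$ is heavy, this law is at most $O(1)$ times the sum over $i$ of the laws in which $y$ is a decoy of type $i$. The block answers in $y$ stay fixed.

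Let $W$ be the set of teacher positions of $y$ that are unread when $y$ is declared heavy. By Lemma 5, the answers in $y$ outside $W$ have bounded likelihood ratio against every type.

If the entry $f_i$ in $y$ has already been read, all answers on $W$ are fresh. Otherwise, because the completion order is random, the teacher answers a uniformly random subset of $W$ whose size $j$ is uniform in $\{0,\dots,|W|\}$. In both cases the answers on $W$ are exchangeable.

Except with negligible probability, their sum is within $O(\kappa\log^2n)$ of $p|W|$. Because of the fresh answers, the sum takes any given value with probability
$$O\Big(\operatorname*{avg}_j\big(1+(|W|-j)p\big)^{-1/2}\Big)=O(1/\kappa).$$
Each value in this range has probability $\Omega(1/\kappa)$ under some type. This proves the claim.

The claim and Lemma 12 bound the probability of (8). It remains to bound the probability that $y$ is heavy and $u$ is exposed. In that event, one of the following holds at $5np/B$ of the positions where $u$ is read:

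- $y$ was answered 1 there;
- the teacher of $y$ has an unused 1 there.

Given the run, the unused teacher values are uniformly arranged. Except with negligible probability, either their density is at most $2p$ or they include only $O(n^{0.1})$ ones. So Markov's inequality bounds the probability by
$$O\Big(\frac B{np}\Big)\sum_v\mathbb E\big[\mathbf 1_{y\text{ heavy}}\,\mathbf 1_{(u,v)\in Q}\,(x_{yv}+p)\big].$$
Here $x_{yv}$ is the answer given, and $v$ ranges over ordinary non-block columns. A heavy $y$ has $(y,v_1)\in Q$. By the claim and Lemma 12, each summand is $\lesssim p\delta^2$. ∎

*Proof of Proposition 6 in the sparse regime.* Let $\sigma$ be the first time that $e_0$ is about to be read or one of its lines is declared heavy, or the end of the run if this never happens. The event $E=\{e_0\in Q\}$ is determined at time $\sigma$. Let $a_0,b_0$ be the lines of $e_0$. Since $e_0$ is not yet a hit,
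$$\mathbf 1[\nu(T)\le1]=\mathbf 1[T\subseteq a_0]+\mathbf 1[T\subseteq b_0]-\mathbf 1[T=\varnothing]+\mathbf 1[\nu(T)=\nu(T-e_0)=1].$$

The first three terms are the empty marking with $U_0=\{a_0\}$, $\{b_0\}$ and $\varnothing$, respectively. By Lemma 10 and (7), they contribute $O(Bq/n^2)$ on $E$. By Lemmas 9, 10 and 13, the last term contributes $\lesssim\ell\delta^2$. Therefore
$$\mathbb E\big[\mathbf 1_E\,h[\nu\le1]_\sigma^2\big]=o(n^{2c}\delta).\tag{9}$$

By (6), Lemma 13 and (1), the remainder has second moment
$$\lesssim\ell^3\delta^2\lesssim p^{3/2}n^{1/4}\delta\lesssim n^{-1/20}\delta.$$
This proves part 1. For part 2, use (3) at the end of the run. By (7), $\mathbb E\,h[\nu=1]^2\lesssim\ell\delta=o(1)$. ∎

## 8 Intermediate thresholds

Here $r=2$. Let $P=p^{-1/2}$. An entry $e$ outside a pair $Y$ of lines is *linked* to $Y$ if both its crossing entries have been read and equal 1.

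We add two rules to the reader. They are applied whenever no completion is in progress, and before $A$ continues.

1. If the ones read so far violate (2), abort.
2. If at least $q/P$ read entries are linked to a pair $Y$ that is not yet special, call $Y$ *special* and declare its lines heavy. Pairs are handled one at a time.

Let $\mathcal S_t$ be the set of special pairs whose lines were completed before time $t$. Call $e_t$ *crowded* if it is linked to more than $100L^2$ pairs of $\mathcal S_t$.

**Lemma 14.** Whatever the answers are:

- there are $\lesssim P$ special pairs;
- there are $\lesssim Pn$ crowded reads;
- for each $Y$, there are $\lesssim q/P$ times $t$ at which $e_t$ is linked to $Y$ and $Y\notin\mathcal S_t$.

*Proof.* Suppose there are $m\le Pn^c$ special pairs and the reader has not aborted. The pairs involve at most $2m\le1/p$ lines. By (2), at most $4m$ lines have more than $5L$ read ones in these lines. An entry outside these $4m$ lines is linked to at most $100L^2$ special pairs. Therefore
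$$mq/P\le O(L^2)(Bq+mn)+4m^2n.$$
This gives $m=O(BL^2P)$, so $m$ never reaches $Pn^c$.

All crowded reads lie in these $4m$ lines, apart from at most $n$ reads after the last check. Finally, once $Y$ reaches its threshold, only $\lesssim Pn$ further reads occur before it joins $\mathcal S_t$. ∎

In particular, (R1)–(R3) still hold.

**Lemma 15.** Let $C$ be based on a pair $Y$, and let $g=D_eh$. Under $\Pr_C$ with a typical teacher, consider the event that the marks are read in order and then $e$ is read.

1. Suppose we also require $e\in\mathcal R$, where $\mathcal R$ is a set of at most $b$ entries defined symmetrically from the run and $Y$. Then the probability is $\lesssim\delta^2b/(n^2p^2)$.
2. Suppose we also require that $e$ is not linked to $Y$ when it is read, or suppose $C$ is lean. Then the probability is $\lesssim\delta^3/p$.

*Proof.* For each of the two crossing entries, distinguish whether it is read as 1 before $e$.

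A marked crossing entry comes after the opening mark of its line, if there is one. So we may answer it with a fresh sample. This costs a factor $O(1/p)$ if it is read as 1, and $O(1)$ otherwise. If a crossing entry has a teacher value 1 that is not used before $e$ is read, change that value to 0. This does not affect the run up to $e$.

We now have an experiment on the two entries $f_y$. Suppose the teacher has $j$ ones at the crossing entries. The permutations of non-block ordinary lines that preserve the teacher move $e$ to $\Omega(n^2p^j)$ places. By symmetry and Lemma 13, the probability in this experiment is $\lesssim\delta^2b/(n^2p^j)$.

So each crossing entry costs $O(1/p)$ in total. It costs only $O(1)$ unless it is read as 1 before $e$ and is either marked or in an opened line. This proves part 1. Part 2 follows by taking $\mathcal R=Q$. ∎

*Proof of Proposition 6 in the intermediate regime.* We use (3) at a stopping time $\sigma$. This is the time from Section 7 for part 1, and the end of the run for part 2. The terms with $\nu\le1$ are bounded exactly as in Section 7. Lemma 13 gives
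$$\mathbb E\,h[\nu=2]_\sigma^2\lesssim\ell^2\delta^2\lesssim p\delta.$$
It suffices to show that the remainder has second moment $\lesssim\sqrt p\,\delta$. Indeed, $\sqrt p\le2n^{-\varepsilon/2}$ and $c\ll\varepsilon$.

Split the weight at time $t$ as
$$\omega_{e_t}=\omega'_t+\sum_{Y\in\mathcal S_t}\mathcal U_Y.$$

*The special pairs.* Let $\sigma_Y$ be the time at which $Y$ is special and both its lines are complete. Every later entry lies outside $Y$. For such entries, $\mathcal U_Y$ does not depend on $e$: it says that $Y$ is the unique minimum cover. Hence the contribution of $Y$ telescopes:
$$\sum_{\sigma_Y<t\le\sigma}\chi_{e_t}(D_{e_t}h)[\mathcal U_Y]_{t-1}=h[\mathcal U_Y]_{\sigma_Y\wedge\sigma}-h[\mathcal U_Y]_\sigma.$$
Apply Cauchy–Schwarz over the $\lesssim P$ special pairs. Then sum over all $Y$, using Lemmas 9, 10 and 13. The total second moment is $\lesssim P\ell^2\delta^2\lesssim\sqrt p\,\delta$.

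*The rest.* Let $\mathcal T_t$ be the set of pairs of $\mathcal S_t$ linked to $e_t$. If $e_t$ is crowded, let $\mathcal T_t=\varnothing$ instead. Then
$$\omega'_t=\sum_{Y\notin\mathcal T_t}\mathcal A_Y\;-\sum_{Y\in\mathcal S_t\setminus\mathcal T_t}\mathcal A_Y\;+\Big(\omega_{e_t}-\sum_Y\mathcal A_Y\Big)-\sum_{Y\in\mathcal S_t}(\mathcal U_Y-\mathcal A_Y).$$
For each of these four weights $\omega$, we bound $\mathbb E\sum_t(D_{e_t}h)[\omega]_{t-1}^2$. We use Lemma 10 just before each $e$ is read, together with (5).

For the first weight, apply Lemma 10 separately to each possible value of $\mathcal T_t$. These events are disjoint, and there are only $\exp(\mathrm{polylog}\,n)$ of them, so the errors are negligible. If $Y\notin\mathcal T_t$, then one of three things holds:

- $e_t$ is not linked to $Y$;
- $e_t$ is linked to $Y$ and $Y\notin\mathcal S_t$;
- $e_t$ is crowded.

Lemmas 14 and 15 give the bound
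$$\lesssim\ell^3\delta^2\Big(\frac\delta p+\frac\delta{Pp^2}+\frac P{np^2}\Big).$$

For the second weight, apply Cauchy–Schwarz over $Y$, at a cost $\lesssim P$. Now $e_t$ is either crowded or not linked to $Y$. This gives
$$\lesssim P\ell^3\delta^2\Big(\frac\delta p+\frac P{np^2}\Big).$$

The last two weights are lean by Lemma 9. Using Cauchy–Schwarz for the fourth, they give $\lesssim P\ell^3\delta^3/p$.

Since $P=p^{-1/2}$ and $\alpha\le1/5$, all these bounds are $\lesssim\ell^3\delta^3p^{-3/2}$. By Lemma 8 and (1), this part of the remainder has second moment
$$\lesssim\ell^4\delta^3p^{-3/2}\lesssim\sqrt p\,\delta.\qquad∎$$

This completes the proof of Proposition 6, and hence of Theorem 1.

## 9 General graph properties

*Proof of Corollary 2.* We follow the split reduction of Gröger [Grö92]. Split the vertices into $V_1,V_2$, of sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$. Make $V_1$ a clique and $V_2$ independent, and leave the edges between them free.

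Suppose this restriction is nontrivial. If the sides differ in size, fix one extra row to be empty or full. At least one of these choices keeps the property nontrivial, since a matrix with one empty row and all others full contains a full row. Theorem 1 then applies.

Otherwise $f$ or $f^*$ accepts a clique on at most $\lceil n/2\rceil$ vertices, with the other vertices isolated. Work with that property, and let $s\ge w(f)$ be the least size of such a clique. Write $R=R(f)$.

A minimal accepted graph has at most $3R$ edges, and a maximal rejected graph misses at most $3R$ edges [SW26, Lemma 5]. So a minimal accepted subgraph of $K_s$ has a vertex of degree at most $6R/s$. In a maximal rejected extension of $K_{s-1}$, some outside vertex misses at most $6R/n$ edges to the clique.

The first graph cannot embed in the second, so $s-1-6R/n<6R/s$. Hence $s=O(\sqrt R)$. ∎

## 10 Conclusion

We have shown that $n^{3/2}$ is not the true exponent for monotone bipartite graph properties. The next problem is to prove the same for all monotone graph properties. By Corollary 2, it is enough to treat those for which the property or its dual accepts a graph on about $n^{3/4}$ vertices.

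Our argument does not cover that case. In a general graph, one vertex already singles out the $n^2p^2$ pairs inside its neighborhood, whereas in a bipartite graph this takes two lines. The quadratic conjecture remains open in both settings.
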